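\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\newcommand{\canset}[1]{\mathcal{T}^{\mathrm{can}}_{#1,\mathrm{smooth}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[Canonical thresholds and contact loci]
{Smooth canonical thresholds and contact loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The canonical threshold of a hypersurface $S$ in a smooth variety $X$ is the
largest $c$ for which $(X,cS)$ is canonical. D.~A. Stepanov proved that in
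dimension 3 these numbers satisfy the ascending chain condition, using the
Minimal Model Program and Kawakita's classification of divisorial
contractions. We give a short proof which uses neither. It counts dimensions
of spaces of jets, and it works in every dimension.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $P\in X$ is a germ of a smooth complex algebraic variety of
dimension $n\geq 2$, and $S$ is an effective integral divisor through $P$,
possibly reducible or nonreduced.
\begin{definition}
The \emph{canonical threshold} $\ct_P(X,S)$ is the largest real number $c$
for which $(X,cS)$ is canonical near $P$. We write $\canset{n}$ for the set
of these numbers as $(X,S)$ runs over all such pairs with $\dim X=n$.
\end{definition}
This is a subset of $(0,1]\cap\Q$. A conjecture of C.~Birkar and
V.~V. Shokurov (\cite{BS}, Conjecture~1.7) predicts, as a special case, that
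it satisfies the ascending chain condition (ACC), i.~e., contains no infinite
strictly increasing sequence. For log canonical thresholds on smooth
varieties, ACC is due to T.~de~Fernex, L.~Ein and M.~Musta\c{t}\u{a}
(\cite{dFEM}). For canonical thresholds we have the main result of
\cite{Stepanov}.
\begin{theorem}[Stepanov]\label{T:Stepanov}
ACC holds for $\canset{3}$.
\end{theorem}
Stepanov runs the Minimal Model Program to realize the threshold on an
extremal divisorial contraction. By M.~Kawakita's theorem (\cite{Kawakita}),
such a contraction to a smooth point is a weighted blow up, and a finiteness
property of Newton diagrams ends the proof. Most of the difficulty lies in
Kawakita's theorem. It depends on the singular Riemann--Roch formula, and
through it on the classification of 3-dimensional terminal singularities.

Theorem~\ref{T:Stepanov} was extended to singular threefolds by J.-J. Chen
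(\cite{Chen1}, \cite{Chen2}) and by J.~Han, J.~Liu and Y.~Luo (\cite{HLL}),
and the 3-dimensional thresholds are now known explicitly (\cite{CCW}).
In \cite{Chen2} the Newton diagrams are replaced by a brief comparison of
weights. Kawakita proved ACC for minimal log discrepancies and $a$-lc
thresholds on smooth threefolds (\cite{Kawakita2}); see \cite{CL} for
recent results on bounded pairs. All the proofs of Theorem~\ref{T:Stepanov}
known to us pass through the classification of divisorial contractions.

Here we prove Theorem~\ref{T:Stepanov} without the Minimal Model Program,
vanishing theorems or any classification. The dimension plays no part in the
argument, so we obtain the following statement, which appears to be new for
$n\geq 4$.
\begin{theorem}\label{T:main}
ACC holds for $\canset{n}$ for every $n\geq 2$.
\end{theorem}

The idea is as follows. A threshold is computed by a family of arcs having
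contact of some order $m$ with $S$ (subsection~\ref{SS:reduction}), and
$m\to\infty$ along an increasing sequence of thresholds $c_j$. We freeze
those coordinates of the arc which are subject to only $o(m)$ conditions.
The other coordinates are then determined up to an order proportional to $m$.
So the equation of $S$ may be replaced by a polynomial of \emph{bounded}
degree in them, with coefficients in $\C[[t]]$
(subsection~\ref{SS:polynomials}). For all such polynomials, one resolution
of singularities supplies a finite set of numbers which has to meet each
interval $[c_j-o(1),c_j]$ (subsection~\ref{SS:discriminants}). This is
impossible when $c_j$ increases strictly.

Apart from Hironaka's resolution and basic facts on dimensions of fibers, we
use two results: the description of discrepancies by jets
(Theorem~\ref{T:EMY}) and Puiseux's theorem with parameters
(Theorem~\ref{T:Puiseux}). Unlike the classification, our method does not
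produce a list of the thresholds.

\begin{remark}
Several of the devices are borrowed. Semicontinuity of dimensions of jet
spaces was applied to thresholds and discrepancies in \cite{Mustata} and
\cite{EMY}. Truncation to bounded degree, in all the variables at once, is
used in \cite{dFM} and \cite{dFEM}. Treating tangent spaces to families of
arcs as $\C[[t]]$-modules is standard in motivic integration (\cite{DL}; see
also \cite{dFD}). Iterated discriminants go back to Jung and Zariski, and
Lemma~\ref{L:codim} is a simple form of the cell decomposition of J.~Denef and
J.~Pas (\cite{Denef}, \cite{Pas}).
\end{remark}

\section{Ascending chain condition for smooth canonical thresholds}

\subsection{Reduction to contact loci}\label{SS:reduction}
Put $\OO=\C[[t]]$, and let $\ord$ be the order in $t$, extended to Puiseux
series. A \emph{cylinder} in $\OO^n$ is the preimage of a constructible subset
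of the affine space $(\OO/t^L)^n$ for some $L$. Closedness, irreducibility,
the codimension, and the local codimension $\codim_x$ at a point $x$ refer to
this subset and do not depend on $L$. The empty set has codimension $+\infty$.
The \emph{contact loci} of a series $f\in\C[[x_1,\dots,x_n]]$ are the closed
cylinders
$$C_k(f)=\{x\in(t\OO)^n\,|\,\ord f(x)\geq k\}\subset\OO^n,\qquad k\geq 0\,.$$

For a prime divisor $E$ over $X$, let $a_E$ be its discrepancy with respect to
$K_X$, and let $b_E$ be its multiplicity in the pullback of $S$. The next
statement is the smooth case of \cite{EMY}, Theorem~2.6.
\begin{theorem}[Ein, Musta\c{t}\u{a}, Yasuda]\label{T:EMY}
Let $f$ be an equation of $S$ in local parameters at $P$, and let
$c,\tau\geq 0$. Then $a_E+1-cb_E\geq\tau$ for all $E$ with center $P$ if and
only if $\codim C_k(f)-ck\geq\tau$ for all $k\geq 0$.
\end{theorem}

\begin{definition}
Let $C_1\supseteq C_2\supseteq\dots$ be closed cylinders and let $c>0$.
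An integer $m\geq 1$ is \emph{$c$-optimal} for $C_\bullet$ if
$C_m\ne\varnothing$ and
$$\codim C_k-ck\geq\codim C_m-cm\qquad\text{for }1\leq k\leq m+1\,.$$
Let $\mathcal{J}_n$ be the set of those $c\in(0,1]$ for which there are
$f\in\C[[x_1,\dots,x_n]]$ and an integer $m$, $c$-optimal for $C_\bullet(f)$,
such that $\codim C_m(f)=cm+1$.
\end{definition}

\begin{lemma}\label{L:reduction}
$\canset{n}\subseteq\{1,\frac12,\frac13,\dots\}\cup
\mathcal{J}_2\cup\dots\cup\mathcal{J}_n$.
\end{lemma}
\begin{proof}
Let $c=\ct_P(X,S)$ and $1/c\notin\Z$. Take $X$ affine and so small that
$(X,cS)$ is canonical, and choose a log resolution on which the strict
transform of $S$ has smooth support. A pair $(X,c'S)$ is canonical exactly
when the coefficients of $c'S$ are at most $1$ and $a_E\geq c'b_E$ for all
exceptional divisors $E$ of this resolution. Since $1/c\notin\Z$, we get
$a_E=cb_E$ for one of them. Let $Z$ be its center, and cut $X$ by $\dim Z$
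general hyperplanes. By Bertini's theorem and adjunction, the resolution
restricts to a resolution of the same kind with the same numerical data.
Replacing $n$ by $\codim Z\geq 2$ and $P$ by a point of $Z$ on the section, we
may thus assume that $E$ has center $P$.

Now Theorem~\ref{T:EMY} gives $\inf_{k\geq 0}(\codim C_k(f)-ck)=1$. As $c$ is
rational, the infimum is attained at some $k=m$. Finally, $m\ne 0$ because
$\codim C_0(f)=n\geq 2$.
\end{proof}

A finite union of sets with ACC has ACC, so Theorem~\ref{T:main} is reduced to
the following one.
\begin{theorem}\label{T:jets}
ACC holds for $\mathcal{J}_n$ for every $n$.
\end{theorem}
We shall deduce it from three lemmas.

\subsection{Reduction to polynomials of bounded degree}\label{SS:polynomials}
Let $r$ and $d$ be positive integers. For a polynomial
$g\in\OO[y_1,\dots,y_r]$ of degree less than $d$ and for $y\in\OO^r$, put
\begin{gather*}
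\mu(g,y)=\min\{\ord g(y),\ d\ord y_1,\dots,\ d\ord y_r\}\,,\\
D_k(g)=\{y\in\OO^r\,|\,\mu(g,y)\geq k\}\,.
\end{gather*}
The dependence on $d$ is left out of the notation.

\begin{lemma}\label{L:freeze}
Let $f\in\C[[x_1,\dots,x_n]]$ and let $m$ be $c$-optimal for $C_\bullet(f)$.
Then $\codim C_m(f)$ is a sum of positive integers $e_1\leq\dots\leq e_n$ with
the following property. Whenever $0\leq s<n$ and $de_{s+1}\geq m$, there is a
polynomial $g\in\OO[y_1,\dots,y_{n-s}]$ of degree less than $d$ such that $m$
is $c$-optimal for $D_\bullet(g)$ and
$$\codim D_m(g)=e_{s+1}+\dots+e_n\,.$$
\end{lemma}
\begin{proof}
We work modulo $t^{m+1}$. Put $N=\codim C_m(f)$, and let $W$ be a smooth
irreducible open subset of codimension $N$ of the reduced variety $C_m(f)$.

A tangent vector $\xi$ to $W$ at $x$ is the velocity of a formal curve
$x(\sigma)$ in $W$, that is, of a vector with entries in
$(\OO/t^{m+1})[[\sigma]]$ such that $x(0)=x$, $t$ divides $x(\sigma)$, and
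$t^m$ divides $f(x(\sigma))$. The curve $x(t\sigma)$ satisfies the same
conditions, so $t\xi$ is tangent to $W$ too. Hence the preimage of the tangent
space in $\OO^n$ is a \emph{submodule} $T\subseteq(t\OO)^n$, of colength $N$ in
$\OO^n$.

Apply Gaussian elimination to $T$. Let $e_1$ be the least order of a
coordinate of a vector in $T$, and renumber the coordinates so that it is
attained by the first one. Pass to the vectors of $T$ with first coordinate
zero, and repeat. We obtain $1\leq e_1\leq\dots\leq e_n$ such that, for
$0\leq s<n$, the module $T_s=T\cap(0\times\OO^{n-s})$ satisfies
\begin{equation}\label{E:lattice}
T_s\subseteq t^{e_{s+1}}\OO^{n-s}\,,\qquad
\dim_\C\OO^{n-s}/T_s=e_{s+1}+\dots+e_n\,.
\end{equation}
In particular $\sum e_i=N$. There are finitely many possibilities for the
numbering and for the $e_i$, and the conditions \eqref{E:lattice} are
constructible in $x$. After shrinking $W$, one choice serves for all $x\in W$.

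Given $s$ and $d$, put $M=e_{s+1}+\dots+e_n$ and write $x=(x',x'')$, where
$x'$ consists of the first $s$ coordinates. By \eqref{E:lattice}, the
projection $x\mapsto x'$ has constant rank on $W$. Its fibers are smooth, with
tangent spaces $T_s$, so they have codimension $M$, and its image has
codimension $N-M$. Choose $(x',x'')\in W$ with $x'$ general in this image, and
let $G_k\subseteq\OO^{n-s}$ be the fiber of $C_k(f)$ over $x'$. The theorem on
the dimension of a general fiber and the optimality of $m$ give
\begin{equation}\label{E:fiber}
\codim G_k\geq\codim C_k(f)-(N-M)\geq M+c(k-m)
\end{equation}
for $1\leq k\leq m+1$.

Let $g$ be the part of degree less than $d$ of the series
$f(x',x''+y)\in\OO[[y]]$. If $k\geq 1$ and $d\ord y_i\geq k$ for all $i$, then
$t$ divides $y$ and $f(x',x''+y)\equiv g(y)\bmod t^k$. Thus
$x''+D_k(g)\subseteq G_k$, and \eqref{E:fiber} yields
$$\codim D_k(g)\geq M+c(k-m)\qquad\text{for }1\leq k\leq m+1\,.$$
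It remains to check that $\codim D_m(g)\leq M$. Let $V$ be the connected
component through $x''$ of the fiber of $W$ over $x'$. By \eqref{E:lattice},
reduction modulo $t^{e_{s+1}}$ has zero differential on $V$, so it is constant
on $V$. Therefore $x''+y\in V$ implies $d\ord y_i\geq de_{s+1}\geq m$ for all
$i$, and then $y\in D_m(g)$ by the congruence above. Since $\codim V=M$, we
are done.
\end{proof}

\subsection{Contact loci and discriminants}\label{SS:discriminants}
Fix $r$ and $d$. Let $A$ be the complex affine space whose coordinates are
$y_1,\dots,y_r$ and the coefficients of a polynomial $g$ of degree less than
$d$ in $r$ variables. A pair $p=(g,y)$ as in subsection~\ref{SS:polynomials}
is the same thing as an arc in $A$, i.~e., an $\OO$-point of $A$.

Define polynomials $h_r,\dots,h_0$ on $A$ as follows. Put
$$h_r=y_1\cdots y_r\,g(y)\,,$$
and let $h_{i-1}$ be the product of the distinct irreducible factors of the
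leading coefficient and the discriminant of $h_i$ with respect to $y_i$.
By descending induction, $h_i=h_i(g,y_1,\dots,y_i)$ is nonzero, squarefree and
divisible by $y_1\cdots y_i$. Put $H=h_0\cdots h_r$.

Call an arc $p=(g,y)$ \emph{admissible} if $H(p)\ne 0$. For such an arc and
$1\leq i\leq r$, put
$$\delta_i(p)=\max_\theta\ \ord(y_i-\theta)\,,\qquad
\lambda(p)=\sum_{i=1}^r\lceil\delta_i(p)\rceil\,,$$
where $\theta$ runs over the roots of $h_i(g,y_1,\dots,y_{i-1},Y)$ in the field
of Puiseux series. Since $0$ is a root and $y_i$ is not, we have
$0\leq\delta_i(p)<\infty$. Writing $\partial_i=\partial/\partial y_i$, we read
from the Newton polygon of the Taylor expansion at $y_i$ that
\begin{equation}\label{E:Newton}
\delta_i(p)=\max_{j\geq 1}\frac{\ord h_i(p)-\ord\partial_i^jh_i(p)}{j}\,.
\end{equation}

We show that $\lambda$ computes codimensions. For this we need Puiseux's
theorem with parameters, the simplest case of the Abhyankar--Jung theorem
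(see \cite{PR}).
\begin{theorem}[Abhyankar, Jung]\label{T:Puiseux}
If the discriminant of a monic polynomial over $\C[[t,w_1,\dots,w_i]]$ is a
power of $t$ times a unit, then all its roots lie in
$\C[[t^{1/\rho},w_1,\dots,w_i]]$ for some positive integer $\rho$.
\end{theorem}

\begin{lemma}\label{L:codim}
\begin{description}
\item[(i)] If $h_0(g)\ne 0$, then every nonempty cylinder $V\subseteq\OO^r$
contains a point $y$ such that $(g,y)$ is admissible and
$\lambda(g,y)\leq\codim V$.
\item[(ii)] If $p=(g,y)$ is admissible and $y\in D_k(g)$, $k\geq 1$, then
$\codim_yD_k(g)\leq\lambda(p)$.
\end{description}
\end{lemma}
\begin{proof}
(i) We may assume that $V$ is irreducible. Looking at the leading
coefficients, we see by induction on $i$ that no $h_i(g,\cdot)$ is the zero
polynomial. Hence $H(g,\cdot)$ does not vanish identically on $V$. Choose $L$
such that $V$ is defined modulo $t^L$ and $\ord H(g,y)<L$ for some $y\in V$.
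Replace $V$ by the dense open subset where all the functions
$\min\{L,\ord\partial_i^jh_i(g,y)\}$, $j\geq 0$, take their least values. Then
$(g,y)$ is admissible for all $y\in V$, and by \eqref{E:Newton} each
$\delta_i$ is constant on $V$, with $0\leq\delta_i<L$.

Fix $y_1,\dots,y_{i-1}$ modulo $t^L$ and choose representatives in $\OO$.
For a point of $V$ beginning with these coordinates, we have
$\ord(y_i-\theta)=\delta_i$ for one of finitely many $\theta$. This leaves
finitely many possibilities for $y_i$ modulo $t^{\lceil\delta_i\rceil}$. So
the image of $V$ modulo $t^L$ has dimension at most
$\sum_i(L-\lceil\delta_i\rceil)$, as required.

(ii) We construct a formal family of arcs in $D_k(g)$ through $y$. Put
$\delta_i=\delta_i(p)$ and $R_i=\C[[t,w_1,\dots,w_i]][1/t]$. For
$\varphi\in R_i[t^{1/\rho}]$, denote by $\varphi(0)$ its value at $w=0$, and
write $t^\varepsilon\mid\varphi$ if all the exponents of $t$ in $\varphi$ are at
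least $\varepsilon$. Then $\varphi$ is a unit if and only if
\begin{equation}\label{E:unit}
\varphi(0)\ne 0\quad\text{and}\quad t^{\ord\varphi(0)}\mid\varphi\,.
\end{equation}
We claim that there are $Y_i\in R_i$, $1\leq i\leq r$, such that
$$Y_i(0)=y_i\,,\quad
\frac{\partial Y_i}{\partial w_i}=t^{\lceil\delta_i\rceil}\,,\quad
h_i(g,Y_1,\dots,Y_i)\text{ is a unit of }R_i\,.$$

To start the induction, note that $h_0(g)$ is a unit of $R_0$. Suppose that
$Y_1,\dots,Y_{i-1}$ have been found. Then the leading coefficient and the
discriminant of $Q(Y)=h_i(g,Y_1,\dots,Y_{i-1},Y)$ are units of $R_{i-1}$.
Divide by the leading coefficient and rescale $Y$ by a power of $t$.
Theorem~\ref{T:Puiseux} then shows that the roots $\theta_j$ of $Q$ lie in some
$R_{i-1}[t^{1/\rho}]$. The differences of distinct roots divide the
discriminant, so they are units.

Put $\varepsilon_j=\ord(y_i-\theta_j(0))$, so that
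$\max_j\varepsilon_j=\delta_i$. Let $\eta$ be the arithmetic mean of the roots
$\theta_l$ with $\varepsilon_l=\delta_i$. This set of roots is invariant under
multiplication of $t^{1/\rho}$ by $\rho$th roots of unity, hence
$\eta\in R_{i-1}$. For each such $l$ and any $j$ we have
$\ord(\theta_l-\theta_j)(0)\geq\varepsilon_j$, so
$t^{\varepsilon_j}\mid\theta_l-\theta_j$ by \eqref{E:unit}. Averaging gives
$t^{\varepsilon_j}\mid\eta-\theta_j$. Now set
$$Y_i=y_i+\eta-\eta(0)+t^{\lceil\delta_i\rceil}w_i\,.$$
For every $j$ the element
$$Y_i-\theta_j=\bigl(y_i-\theta_j(0)\bigr)+(\eta-\theta_j)
-(\eta-\theta_j)(0)+t^{\lceil\delta_i\rceil}w_i$$
is divisible by $t^{\varepsilon_j}$ and has order $\varepsilon_j$ at $w=0$.
So it is a unit, and therefore $Q(Y_i)$ is a unit. This proves the claim.

In particular, the factors $Y_1,\dots,Y_r$ and $g(Y)$ of $h_r(g,Y)$ are units.
By \eqref{E:unit} they are power series, and $t^k$ divides $g(Y)$ and all
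$Y_i^d$. Substitute $w_i=\sum_{j<k}w_{ij}t^j$ with new variables $w_{ij}$.
Then $Y$ becomes a morphism from the formal neighborhood of $0$ in
$(\OO/t^k)^r$ to $D_k(g)$ modulo $t^k$, taking $0$ to $y$. Its differential is
multiplication by the matrix $(\partial Y_i/\partial w_j)(0)$ over $\OO$. This
matrix is triangular with determinant $t^{\lambda(p)}$, so the differential has
rank at least $rk-\lambda(p)$. Restricting the morphism to a complement of the
kernel, we embed a smooth formal germ of at least this dimension into $D_k(g)$
modulo $t^k$ at $y$.
\end{proof}

\begin{lemma}\label{L:finite}
There are a finite set $\Sigma\subset\Q$ containing $0$ and a constant $B$,
both depending only on $r$ and $d$, with the following property. If $m$ is
$c$-optimal for $D_\bullet(g)$, and $c'$ is the largest element of $\Sigma$ not
exceeding $c$, then
$$\codim D_m(g)\leq c'm+B\,.$$
\end{lemma}
\begin{proof}
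Choose a positive integer $q$ divisible by all $j$ with
$1\leq j\leq\max_i\deg_{y_i}h_i$. Consider the following ideals on $A$:
$$\mathfrak{a}=\bigl(g(y),y_1^d,\dots,y_r^d\bigr)\,,\quad
\mathfrak{b}_i=\bigl(h_i^q,\ h_i^{q-q/j}(\partial_i^jh_i)^{q/j}\ \big|\
1\leq j\leq\deg_{y_i}h_i\bigr)\,.$$
Along an admissible arc $p$, the ideal $\mathfrak{a}$ has order $\mu(p)$, and
by \eqref{E:Newton} the ideal $\mathfrak{b}_i$ has order
$q\ord h_i(p)-q\delta_i(p)$. Let $\pi\colon\widetilde{A}\to A$ be a log
resolution of $H\mathfrak{a}\mathfrak{b}_1\cdots\mathfrak{b}_r$ which is an
isomorphism over $\{H\ne 0\}$, and let $F_l$ be the components of
$\pi^{-1}\{H=0\}$. Admissible arcs in $A$ correspond bijectively to arcs in
$\widetilde{A}$ whose orders of contact $u_l$ with all the $F_l$ are finite.
Our ideals become divisors supported on the $F_l$, so
\begin{equation}\label{E:linear}
\mu(p)=\sum_lu_l\mu_l\,,\qquad \delta_i(p)=\sum_lu_l\nu_{il}
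\end{equation}
with constants $\mu_l\in\Z_{\geq 0}$ and $\nu_{il}\in\frac1q\Z$. Put
$\nu_l=\sum_i\nu_{il}$ and
$$\Sigma=\{0\}\cup\{\nu_l/\mu_l\,|\,\mu_l>0\}\,,\qquad
B=r+q\sum_l|\nu_l|\,.$$

Let $m$ be $c$-optimal for $D_\bullet(g)$ and put $N=\codim D_m(g)$. Adding
multiples of $t^{m+1}$ to the coefficients of $g$ does not change $D_k(g)$ for
$k\leq m+1$, so we may assume that $h_0(g)\ne 0$. By optimality
$\codim D_{m+1}(g)>N$, hence $V=D_m(g)\setminus D_{m+1}(g)$ has codimension
$N$. The two parts of Lemma~\ref{L:codim} now give an admissible arc $p=(g,y)$
with
$$\mu(p)=m\,,\qquad\lambda(p)=N\,.$$
Let $u_l$ be the orders of contact of its lift $\widetilde{p}$. We claim that
\begin{equation}\label{E:slope}
u_l>q\quad\Longrightarrow\quad\nu_l\leq c\mu_l\,.
\end{equation}

Suppose that $u_l>q$. Take local coordinates at $\widetilde{p}(0)$ in which
the components of $\pi^{-1}\{H=0\}$ are coordinate hyperplanes and
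$F_l=\{z_1=0\}$. For $\sigma\in\C$, add $\sigma t^{u_l-q}$ to the coordinate
$z_1$ of $\widetilde{p}$, and let $p_\sigma=(g_\sigma,y_\sigma)$ be the image
of this arc in $A$. Its coefficients are polynomials in $\sigma$, and $p_0=p$.
For $\sigma\ne 0$ the order $u_l$ drops by $q$ and the other orders do not
change. By \eqref{E:linear}, each $\delta_i$ drops by the integer $q\nu_{il}$,
so
$$\mu(p_\sigma)=k:=m-q\mu_l\,,\qquad\lambda(p_\sigma)=N-q\nu_l\,.$$
Here $1\leq k\leq m$, because either $\mu_l=0$ or $k\geq(u_l-q)\mu_l>0$.
Lemma~\ref{L:codim}~(ii) shows that
$$\codim_{y_\sigma}D_k(g_\sigma)\leq N-q\nu_l\qquad\text{for }\sigma\ne 0\,.$$
Modulo $t^k$, the sets $D_k(\cdot)$ are the fibers of the projection
$(g,y)\mapsto g$ of the algebraic set $\{\mu\geq k\}$, and this set contains
$p_\sigma$ for all $\sigma$, including $0$. The local dimension of the fibers
of a morphism is upper semicontinuous on the source (Chevalley's theorem,
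\cite{EGA}, 13.1.3). So the last inequality also holds for $\sigma=0$.
Together with the optimality of $m$, it gives
$$N-cm\leq\codim D_k(g)-ck\leq N-q\nu_l-c(m-q\mu_l)\,,$$
which proves \eqref{E:slope}.

By the definition of $\Sigma$, the inequality $\nu_l\leq c\mu_l$ implies
$\nu_l\leq c'\mu_l$. Treating the terms with $u_l>q$ and with $u_l\leq q$
separately, we conclude that
\[
N=\lambda(p)\leq r+\sum_lu_l\nu_l\leq
r+c'\sum_lu_l\mu_l+q\sum_l|\nu_l|=c'm+B\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:jets}]
Assume that $c_1<c_2<\dots$ lie in $\mathcal{J}_n$, and let $c$ be their
limit. Choose $f_j$ and $m_j$ for $c_j$ as in the definition of
$\mathcal{J}_n$. The $c_j$ are distinct numbers in $(0,1]$ and $c_jm_j\in\Z$,
so $m_j\to\infty$. Let $e_{1,j}\leq\dots\leq e_{n,j}$ be the integers given by
Lemma~\ref{L:freeze}; their sum is $c_jm_j+1$. Passing to a subsequence, we
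may assume that $e_{i,j}/m_j\to\omega_i$ for every $i$. Then
$\sum\omega_i=c>0$, so for some $s$ with $0\leq s<n$ we have
$$\omega_1=\dots=\omega_s=0<\omega_{s+1}\leq\dots\leq\omega_n\,.$$
Fix an integer $d>1/\omega_{s+1}$, take $\Sigma$ and $B$ from
Lemma~\ref{L:finite} for this $d$ and $r=n-s$, and let $c^*$ be the largest
element of $\Sigma$ which is \emph{strictly} less than $c$. For large $j$ we
have $de_{s+1,j}\geq m_j$. Since $c_j<c$, Lemmas~\ref{L:freeze}
and~\ref{L:finite} give
$$e_{s+1,j}+\dots+e_{n,j}\leq c^*m_j+B\,.$$
Dividing by $m_j$ and passing to the limit, we get $c\leq c^*$. This
contradiction proves Theorem~\ref{T:jets}, and with it Theorems~\ref{T:main}
and~\ref{T:Stepanov}.
\end{proof}

\begin{example}
For $a\geq 2$ and $b\geq 1$, the Brieskorn singularity
$x_1^{ab}+x_2^{ab}+x_3^a=0$ has canonical threshold $1/a+1/(ab)$
(\cite{Stepanov}, Section~3). One can take $m=ab$, with $W$ open in
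$t\OO\times t\OO\times t^b\OO$ and $(e_1,e_2,e_3)=(1,1,b)$. As $b\to\infty$ the
degree of the equation is unbounded, but freezing $x_1$ and $x_2$ leaves a
polynomial of degree $a$ in one variable. It accounts for the term $1/a$, which
the thresholds approach from above.
\end{example}

\end{document}
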